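\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\HF}{\widehat{HF}}
\newcommand{\CF}{\widehat{CF}}
\newcommand{\HFK}{\widehat{HFK}}
\renewcommand{\d}{\partial}
\newcommand{\x}{{\bf x}}
\newcommand{\co}{{\bf c}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Tight contact structures \\ on all but one Dehn filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that all irreducible Dehn fillings of an irreducible 3-manifold with torus boundary, with at most one exception, carry a tight contact structure for a suitable orientation. The proof pairs the Heegaard Floer invariants of a positive and a negative contact structure, by simplifying a Honda--Kazez--Mati\'c diagram away from the contact generator. An example shows that the underlying theorem on contact invariants is sharp.
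\end{abstract}

\maketitle

\section{Introduction}

It is still not known which closed 3-manifolds carry tight contact structures. Etnyre and Honda \cite{EH} proved that the Poincar\'e sphere $P$ has none for one of its orientations, so that $P\#-P$ has none for either orientation. An irreducible manifold does have one if its first Betti number is positive \cite{Ga, ET, KR} or if it is toroidal \cite{Co, HKM1}, and the Seifert fibered case was settled in \cite{LS2}. This leaves the hyperbolic rational homology spheres. For these the question is open even if one is allowed to choose the orientation.

The main source of such manifolds is Dehn filling of a manifold $M$ with torus boundary. Tight fillings have been constructed when $M$ is the exterior of a knot with large Thurston--Bennequin number \cite{LS1}, when $M$ is fibered \cite{R, HP}, and when the slope is close to the longitude of a knot \cite{LR}. The result closest to ours is due to Li, Wan and Zhou \cite{LWZ}: every negative surgery on a knot in $S^3$ has a contact structure $\xi$ with nonzero Ozsv\'ath--Szab\'o invariant $c(\xi)$. Such a structure is tight \cite{OS}. Their proof uses the surgery formula for knots in $S^3$. For a general one-cusped hyperbolic manifold it appears to have been unknown whether all but finitely many fillings carry a tight structure, with either orientation.

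We answer this question for every irreducible $M$. The essential case is $b_1(M)=1$, where the slopes other than the rational longitude lie on a line. We find a point of this line such that every filling on one side of it has a positive contact structure with nonzero invariant, and every filling on the other side has a negative one. Thus there is at most one exceptional slope on the line. We also show that the core of an exceptional filling has rational genus at least $1/2$. Both bounds are attained by hyperbolic or satellite knots in $P\#-P$. The existence problem for all hyperbolic manifolds is not settled here, and neither is the filling problem with a prescribed orientation.

A sutured hierarchy of $M$ produces two contact structures, one positive and one negative, whose sutured invariants are nonzero \cite{HKM3}; the argument of \cite{LWZ} also starts from such a structure. Either invariant may die in a filling. For the right-handed trefoil the positive one dies at slope $1$, and for the figure-eight knot both die in $S^3$. To play the two invariants against each other, we need to know that they pair nontrivially. They lie in dual vector spaces, which are one-dimensional if $M$ is fibered. In general these spaces are larger, and the two invariants are represented in unrelated Heegaard diagrams.

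We get around this by Legendrian surgery, in a step that resembles an argument of Plamenevskaya \cite{P}. She observed that the diagram of \cite{HKM2} has a standard half, which carries the contact generator, and that the other half can be simplified by changing only the monodromy. In \cite{P} the changes are the isotopies of Sarkar and Wang \cite{SW}. We use right-handed Dehn twists, and continue until the contact generator is the only generator left. The pairing can then be read off. The fact, also noted in \cite{P}, that the vanishing of $c(\xi)$ is decided by domains passing through the thin strips of the standard half lets us pass from $M$ to its fillings.

\section{The Main Result}

We begin with the tools that we need. Coefficients are in $\F=\Z/2$, sutured manifolds are balanced, and contact structures are cooriented and positive; a negative structure on $N$ is regarded as a structure on $-N$. Put $V(N,\gamma)=SFH(-N,-\gamma)$, or simply $V(N)$. The spaces $V(N,\gamma)$ and $V(-N,\gamma)$ are dual, and we write $\langle\ ,\ \rangle$ for the pairing.

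A contact structure $\xi$ on $N$ with convex boundary and dividing set $\gamma$ has a \emph{contact class} $EH(\xi)\in V(N,\gamma)$, which vanishes if $\xi$ is overtwisted \cite{HKM3}. It is defined by a partial open book. This consists of a surface $S$, a union $Q\subset S$ of disjoint strips around properly embedded arcs $a_1,\dots,a_k$, and an embedding $h:Q\to S$ that is the identity near $Q\cap \d S$. Let $b_i$ be a push-off of $a_i$ that meets it in one point $c_i$, with endpoints moved in the direction of $\d S$. The Heegaard surface is $\Sigma=Q_{1/2}\cup -S_0$, and the curves are
$$
\alpha_i=a_i\times\{1/2\}\cup a_i\times\{0\},\qquad \beta_i=b_i\times\{1/2\}\cup h(b_i)\times\{0\}.
$$
The generator $\co=(c_1,\dots,c_k)$ on $Q_{1/2}$ represents $EH(\xi)$. For a closed manifold $Y$ one uses an open book: $Q$ is replaced by $S$, the arcs cut $S$ into a disk, and a basepoint $z_0$ is placed on $S_{1/2}$ outside the thin strips between the $a_i$ and the $b_i$. Then $\co$ represents $c(\xi)\in\HF(-Y)$ \cite{HKM2}.

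We use the following three facts.

\smallskip
(A) If $N\subset \operatorname{int} N'$ and every component of $N'\setminus N$ meets $\d N'$, a contact structure on $N'\setminus \operatorname{int} N$ compatible with the sutures induces a \emph{gluing map} $V(N)\to V(N')$. These maps compose, preserve contact classes, and respect the gluing of relative Spin$^c$ structures \cite{HKM4, J2}. A contact 1-handle adds a band to the boundary of the Heegaard surface, and its gluing map is the identity on the chain complex \cite{JZ}.

\smallskip
(B) Surgery on a framed link in the interior of $N$ induces a cobordism map, and such maps commute with gluing maps. If $N_0$ is obtained from $N$ by Legendrian surgery, the map $V(N_0)\to V(N)$ preserves the contact class \cite[\S 11]{J2}. Turning a sutured cobordism around transposes its map \cite[Theorem 1.3]{JZ}. So the transpose of a surgery map is a surgery map, and the transpose of the gluing map of a collar $\d N\times I$ is the gluing map of the same collar, attached to $-N$ along its other end.

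\smallskip
(C) Let $(N,\gamma)$ be obtained by decomposing $(M,\Gamma)$ along a connected surface $F$ with nonempty boundary, each of whose boundary components meets $\Gamma$. We call such a decomposition \emph{good}. Give $F$ the dividing set consisting of boundary-parallel arcs that corresponds to the decomposition \cite{HKM1}. Then contact structures on $N$ glue up to structures on $M$, and (A) gives a map $i:V(N)\to V(M)$. It sends nonzero contact classes to nonzero contact classes \cite[Theorem 6.2]{HKM3}. These lie in the summand of $V(M)$ given by the \emph{outer} Spin$^c$ structures, those represented by a vector field nowhere equal to the negative normal of $F$. This summand is isomorphic to $V(N)$ \cite[Theorem 1.3]{J1}. In the same way we get $j:V(-N)\to V(-M)$. Passing to $-M$ reverses both the vector field of a generator and the normal of $F$, so the two outer summands are dual to each other. Finally, a taut sutured manifold is reduced to a product by a sequence of good decompositions \cite[Theorem 8.2 and Lemma 4.5]{J1}.

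\smallskip
Now let $M$ be compact, oriented and irreducible, with torus boundary and $b_1(M)=1$. An \emph{angle} is a point $\eta$ of the universal cover $\R$ of the circle of rays in $H_1(\d M;\R)$ that lies over a rational ray. Let $v_\eta$ be the primitive vector on this ray, so that $v_{\eta+\pi}=-v_\eta$. We take $v_0$ to be the rational longitude, and let angles increase in the direction in which the dividing slopes of a contact structure turn as we move out of $M$. The fillings $M(\mu)$ with $0<\mu<\pi$ are exactly those that are rational homology spheres. If $F$ is a norm-minimizing surface generating $H_2(M,\d M)$, the \emph{rational genus} \cite{CG} of the core of $M(\mu)$ is $\chi_-(F)/(2|v_\mu\cdot F|)$.

\begin{theorem}\label{main} Let $M$ be as above, and let $0<\mu<\nu<\pi$ be angles. Then at least one of $M(\mu)$ and $-M(\nu)$ carries a contact structure $\xi$ with $c(\xi)\neq 0$. Hence there is a number $s\in[0,\pi]$ such that $M(\mu)$ carries such a structure whenever $0<\mu<s$, and $-M(\mu)$ does whenever $s<\mu<\pi$.
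\end{theorem}

\begin{theorem}\label{genus} Suppose that a rational homology sphere $Y$ contains a knot with irreducible exterior and rational genus less than $1/2$. Then $Y$ or $-Y$ carries a contact structure $\xi$ with $c(\xi)\neq0$.
\end{theorem}

The first step is to simplify the monodromy. The relation between contact handles and surgery behind the next lemma is also used by Baldwin and Sivek \cite{BS}.

\begin{lemma}\label{simplify} Let $\xi$ be a contact structure on $(N,\gamma)$. We can attach contact 1-handles to obtain $(N^+,\xi^+)$, and then perform Legendrian surgery in the interior of $N^+$, so that the result $N_0$ is a product sutured manifold and its contact class is the generator $1$ of $V(N_0)=\F$.
\end{lemma}

\begin{proof} Choose a partial open book as above. For each $i$ attach a band $B_i$ to $S$, with one foot next to each end of $a_i$. Place the feet just outside $Q$, on the right as seen by someone entering $S$ along $a_i$ at that end. This attaches contact 1-handles to $N$.

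Let $d_i$ be the closed curve that runs over $B_i$ and returns alongside $h(a_i)$. By the position of the feet, $d_i$ crosses $h(a_i)$ exactly once. It misses the other arcs $h(a_j)$ and the other curves $d_j$. Both sides of $d_i$ reach the boundary of the page within $B_i$, so the $d_i$ can be simultaneously Legendrian realized on a page. Legendrian surgery on them replaces $h$ by $h_0=\tau_{d_1}\cdots\tau_{d_k}\circ h$, where $\tau$ denotes a right-handed Dehn twist.

The arc $h_0(b_i)$ follows $h(b_i)$ to the crossing with $d_i$ and turns right. It runs back to the first foot, passes over $B_i$, returns to the crossing, and follows $h(b_i)$ to its end. The two excursions to the crossing retract, so after an isotopy $h_0(b_i)$ runs directly over $B_i$ and misses all the $a_j$. Nothing has changed on $Q_{1/2}$. Therefore $c_1,\dots,c_k$ are the only intersection points of the new diagram. It destabilizes to a diagram without curves, and $\co$ is its only generator.
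\end{proof}

\begin{lemma}\label{pair} For a good decomposition as in {\rm (C)} and contact classes $e\in V(N)$ and $e'\in V(-N)$, we have $\langle i(e),j(e')\rangle=\langle e,e'\rangle$. In particular, every taut sutured manifold $N$ has contact classes $e\in V(N)$ and $e'\in V(-N)$ with $\langle e,e'\rangle=1$.
\end{lemma}

\begin{proof} Apply Lemma \ref{simplify} to a contact structure with class $e$. Since the decomposition is good, every component of $\gamma$ contains an arc of $\Gamma$. Slide the feet of the 1-handles along $\gamma$ into such arcs. The same handles can then be attached to $M$, giving a manifold $M^+$ that decomposes along $F$ into $N^+$. By (A), the 1-handle maps preserve the pairings and commute with $i$ and $j$. So we may assume that $N=N^+$ and $M=M^+$.

Let $M_0$ be the result of performing the surgery of Lemma \ref{simplify} inside $M$. It decomposes along $F$ into $N_0$, with gluing maps $i_0$ and $j_0$. Since $N_0$ is a product, the generators of $V(N_0)$ and $V(-N_0)$ are both contact classes. By (C), their images under $i_0$ and $j_0$ are nonzero elements of dual one-dimensional summands. Thus $i_0$ and $j_0$ preserve the pairing.

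Let $f:V(N_0)\to V(N)$ and $g:V(M_0)\to V(M)$ be the surgery maps. By (B) we have $f(1)=e$, $\ i f=g i_0$ and $g^*j=j_0f^*$. Hence
$$
\langle i(e),j(e')\rangle=\langle g i_0(1),j(e')\rangle=\langle i_0(1),j_0f^*(e')\rangle=\langle 1,f^*(e')\rangle=\langle e,e'\rangle.
$$
The last claim holds for products, and follows in general by induction along the hierarchy in (C).
\end{proof}

Lemma \ref{pair} is a sutured analog of the pairing between the two contact structures approximating a taut foliation of a closed manifold; see \cite{KM, Lin}. Next we compare the invariant of a closed manifold with that of a knot exterior. For null-homologous knots, closely related statements appear in \cite{Go, EVZ}.

\begin{lemma}\label{strips} Let $L$ be a Legendrian knot in a contact rational homology sphere $(Y,\xi)$ with $c(\xi)=0$. After $L$ is stabilized sufficiently many times with each sign, the contact class of its exterior vanishes.
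\end{lemma}

\begin{proof} Put $L$ on the page $S_{1/2}$ of an open book, so that it crosses $a_1$ once and misses the other arcs. There are two thin strips between $a_1$ and $b_1$, which we label $+$ and $-$. A second basepoint in one of them gives a diagram for $L$, and the two choices give the two orientations of $L$ \cite{LOSS}. The corresponding Alexander gradings satisfy
$$
2A_\pm(\co)=tb_\Q(L)\mp rot_\Q(L)+1;
$$
see \cite[Theorem 4.1]{OSt}, and \cite[\S 3.1]{LWZ} for rationally null-homologous knots. A pair of opposite stabilizations lowers both numbers $A_\pm(\co)$ by one. We may therefore assume that $L$ has been stabilized so that, for both orientations, $\HFK(-Y,L)$ vanishes in all gradings below $A_\pm(\co)$.

Let $C$ be the summand of $\CF(-Y)$ in the Spin$^c$ structure of $\co$. For each generator $\x$ of $C$ there is a unique domain from $\x$ to $\co$ with multiplicity zero at $z_0$. Let $m_\pm(\x)$ be its multiplicities in the two strips, so that $A_\pm(\x)=A_\pm(\co)-m_\pm(\x)$. The other two quadrants at $c_1$ belong to the region of $z_0$. The corner condition at $c_1$ thus gives
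$$
m_+(\x)+m_-(\x)=\begin{cases}0&\text{if } c_1\in\x,\\ 1&\text{otherwise.}\end{cases}
$$

Holomorphic disks have nonnegative multiplicities, so the generators with $m_\pm\le0$ span a subcomplex $C_\pm$. The quotient $C/C_\pm$ is filtered by $m_\pm$, and its graded pieces are summands of the knot Floer complex in gradings below $A_\pm(\co)$. So $C/C_\pm$ is acyclic. The corner condition shows that $C_++C_-=C$. Setting $C_0=C_+\cap C_-$, we find that
$$
C/C_0\cong C/C_+\oplus C/C_-
$$
is acyclic. Since $\co\in C_0$ is a boundary in $C$, it is a boundary in $C_0$.

The exterior of $L$ has a partial open book with the same page and monodromy and with arcs $a_2,\dots,a_k$ \cite{HKM3, SV}. Its complex is the subcomplex $C'\subset\CF(-Y)$ spanned by the generators containing $c_1$, and $\co$ represents its contact class. Indeed, a nonnegative domain that misses $z_0$ and joins two such generators vanishes near $c_1$, so it has no boundary on $\alpha_1$ or $\beta_1$. In particular the differential of $C'$ preserves $m_\pm$. As $C_0$ is spanned by the generators of $C\cap C'$ with $m_+=m_-=0$, it is a summand of $C'$. Hence $\co$ is a boundary in $C'$.
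\end{proof}

We return to the manifold $M$ with torus boundary. Let $\Gamma_\eta$ consist of two sutures parallel to $v_\eta$, and put $V_\eta=V(M,\Gamma_\eta)$. Call two angles $\eta<\eta'<\eta+\pi$ \emph{neighbors} if $v_\eta, v_{\eta'}$ is a basis of $H_1(\d M)$. By \cite{Ho}, neighbors are joined by exactly two basic slices on $T^2\times I$, with relative Euler classes $\pm(v_{\eta'}-v_\eta)$. Denote their gluing maps by $\psi^\pm_{\eta,\eta'}:V_\eta\to V_{\eta'}$. For arbitrary $\eta<\eta'$, define $\psi^\pm_{\eta,\eta'}$ by composing maps of the given sign along a chain of neighbors. The chain does not matter, because subdividing a basic slice gives basic slices of the same sign. We drop the subscripts when they are clear.

Fix an angle $\mu$. Its neighbors in $(\mu-\pi,\mu)$ form an increasing sequence $\theta_n$, $n\in\Z$, with $v_{\theta_{n+1}}=v_{\theta_n}+v_\mu$, which accumulates at both ends of the interval. A contact structure on $(M,\Gamma_{\theta_n})$ is the exterior of a Legendrian knot in $M(\mu)$, and the two basic slices from $\theta_n$ to $\theta_{n+1}$ perform its two stabilizations. Consecutive slices of this kind can be interchanged \cite{Ho}, so $\psi^+\psi^-=\psi^-\psi^+$ as maps $V_{\theta_n}\to V_{\theta_{n+2}}$. Honda's bypass triangle (see \cite[\S 6]{EVZ} and \cite{LeS}) gives exact sequences
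\begin{equation}\label{exact}
V_{\mu-\pi}\xrightarrow{\ \psi^\pm\ }V_{\theta_{n-1}}\xrightarrow{\ \psi^\mp\ }V_{\theta_n}\xrightarrow{\ \psi^\pm\ }V_\mu .
\end{equation}
The signs alternate because two consecutive bypasses of a triangle form an overtwisted layer.

\begin{lemma}\label{back} Suppose that $w\in V_{\theta_n}$ and $(\psi^+)^b w=0$ in $V_{\theta_{n+b}}$ for some $b\geq 0$. Then $w$ lies in the image of $\psi^-_{\theta_m,\theta_n}$ for every $m<n$.
\end{lemma}

\begin{proof} The map $\psi^+_{\theta_n,\mu}$ factors through $(\psi^+)^b$, so it kills $w$. By \eqref{exact}, $w=\psi^-w'$ for some $w'\in V_{\theta_{n-1}}$. Then $\psi^-(\psi^+)^bw'=(\psi^+)^bw=0$. Using \eqref{exact} again, we find $z\in V_{\mu-\pi}$ with
$$
(\psi^+)^bw'=\psi^+_{\mu-\pi,\theta_{n+b-1}}z=(\psi^+)^b\,\psi^+_{\mu-\pi,\theta_{n-1}}z.
$$
The element $w''=w'+\psi^+_{\mu-\pi,\theta_{n-1}}z$ satisfies $\psi^-w''=w$ and $(\psi^+)^bw''=0$. Now repeat the argument with $w''$.
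\end{proof}

The last lemma is a version for gluing maps of the vanishing theorem for Giroux torsion \cite{GHV}. Its proof follows the approach of Massot \cite{Ma} and Mathews \cite{Mat}.

\begin{lemma}\label{torsion} For every angle $\eta$ we have $\psi^+_{\eta,\eta+2\pi}=\psi^-_{\eta,\eta+2\pi}$. If $\eta'>\eta+2\pi$, then $\psi^\pm_{\eta,\eta'}=0$.
\end{lemma}

\begin{proof} Write $T^2\times I=A\times S^1$, where $A$ is an annulus and $S^1$ is parallel to $v_\eta$. A dividing set $\Lambda\subset A$ with two endpoints on each boundary circle determines an $S^1$-invariant contact structure, and so a gluing map $\Phi_\Lambda:V_\eta\to V_\eta$. The two layers that turn by $2\pi$ correspond to the two dividing sets $\Lambda^\pm$ consisting of the core circle and a boundary-parallel arc at each end \cite{Ho}.

Take an arc that joins the two arcs of $\Lambda^\pm$ and crosses the core once. Its neighborhood $D$ meets $\Lambda^\pm$ in three parallel strands. Rotating these strands in $D$ by a sixth of a turn in either direction gives two other dividing sets. The three resulting contact classes of $D\times S^1$ add up to zero \cite[\S 7]{HKM4}. By (A), each of the three maps $\Phi_\Lambda$ is obtained by tensoring with the corresponding class and then applying one and the same gluing map, defined on $M\sqcup(D\times S^1)$. So the three maps add up to zero as well.

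Each of the two new dividing sets consists of two arcs crossing $A$. In one of them the arcs make a half turn to the right, and in the other a half turn to the left. They are therefore $J$ and $\tau J$ for some $J$, where $\tau$ is the Dehn twist of $A$, and
$$
\Phi_{\Lambda^\pm}=\Phi_J+\Phi_{\tau J}.
$$
Since $\tau$ preserves $\Lambda^\pm$, the same identity holds with any $\tau^kJ$ in place of $J$. These are all the dividing sets made of two crossing arcs with the given signs on $\d A$. So we can use the same $J$ for $\Lambda^+$ and $\Lambda^-$, and the first claim follows.

For the second, put $\omega=\eta+2\pi$, so that $\psi^\pm_{\eta,\eta'}=\psi^\pm_{\omega,\eta'}\psi^\mp_{\eta,\omega}$. Choose a neighbor $\omega'\in(\omega,\eta')$ of $\omega$, and define $\omega''\in(\omega-\pi,\omega)$ by $v_{\omega''}=v_\omega-v_{\omega'}$. The composition then contains the factor $\psi^\pm_{\omega,\omega'}\psi^\mp_{\omega'',\omega}$. This is zero by \eqref{exact} with $\mu=\omega''+\pi$.
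\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] If $M$ is a solid torus, its fillings are Stein fillable with both orientations and the theorem follows from \cite{OS}. Otherwise choose a connected, incompressible, norm-minimizing surface $F$ generating $H_2(M,\d M)$, with coherently oriented boundary. It is not a disk. Let $\sigma\in(\nu,\pi)$ be a neighbor of $0$. Each component of $\d F$ meets $\Gamma_\sigma$ twice, and decomposing $(M,\Gamma_\sigma)$ along $F$ gives the taut sutured manifold complementary to $F$. By Lemma \ref{pair} there are contact classes
$$
x=EH(\xi)\in V_\sigma,\qquad y\in V(-M,\Gamma_\sigma)=V_\sigma^*,\qquad y(x)=1,
$$
where $F$ is convex in $\xi$ and has one boundary-parallel dividing arc at each boundary component.

The structure $\xi$ is tight because $x\ne0$. As $F$ is not a disk, one of the dividing arcs gives a bypass for $\d M$ along a curve parallel to $v_0$. Since $0$ and $\sigma$ are neighbors, this bypass splits off a basic slice from $0$ to $\sigma$ \cite[Part I, \S 3.4]{Ho}; compare \cite{EV}. Everything above is symmetric in the two signs, so we may assume that $x=\psi^-_{0,\sigma}x_0$ for a contact class $x_0\in V_0$. For angles $0<\eta<\sigma$ put
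$$
x_\eta=\psi^-_{0,\eta}x_0,\qquad y_\eta=y\circ\psi^-_{\eta,\sigma}.
$$
By (A) and (B), these are contact classes of $(M,\Gamma_\eta)$ and $(-M,\Gamma_\eta)$. They satisfy $y_\eta(x_\eta)=1$.

Suppose that every contact structure on $M(\mu)$ has vanishing invariant. If $\theta_l>0$, then $x_{\theta_l}$ is the class of the exterior of a Legendrian knot in $M(\mu)$. Lemma \ref{strips} gives $(\psi^+)^b(\psi^-)^bx_{\theta_l}=0$ for large $b$. With $n=l+b$ this reads
\begin{equation}\label{killed}
(\psi^+)^b x_{\theta_n}=0.
\end{equation}
By Lemma \ref{back}, there are angles $\eta>\mu-\pi$, arbitrarily close to $\mu-\pi$, for which
$$
x_{\theta_n}=\psi^-_{\eta,\theta_n}x'\quad\text{for some } x'\in V_\eta .
$$

Suppose also that every contact structure on $-M(\nu)$ has vanishing invariant. For $-M$ the angles run in the opposite direction, and by (B) the basic slice maps are the transposes of the $\psi^\pm$. The same argument therefore gives a neighbor $\rho\in(\nu,\sigma)$ of $\nu$, and angles $\eta'<\nu+\pi$ arbitrarily close to $\nu+\pi$, for which
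$$
y_\rho=y'\circ\psi^-_{\rho,\eta'}\quad\text{for some } y'\in V_{\eta'}^* .
$$
Since $\theta_n<\mu<\nu<\rho$, we obtain
$$
1=y_\rho(x_\rho)=y'(\psi^-_{\eta,\eta'}x').
$$
But $\mu<\nu$, so we can arrange that $\eta'-\eta>2\pi$. This contradicts Lemma \ref{torsion} and proves the first claim.

For the second, let $s$ be the infimum of the angles $\mu\in(0,\pi)$ for which all contact structures on $M(\mu)$ have vanishing invariant, with $s=\pi$ if there are none.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genus}] Let $M$ be the knot exterior and $Y=M(\mu)$. Again we may assume that $M$ is not a solid torus. We keep the notation of the previous proof, with $\nu=\mu$, and suppose that all invariants vanish on both $Y$ and $-Y$.

Put $p=|v_\mu\cdot F|$, so that $-\chi(F)<p$. For an element $w\in V_\eta$ lying in a single Spin$^c$ structure, let $\epsilon(w)\in H_1(M)$ be the dual of the relative Euler class of that structure. By (A), the map $\psi^\pm_{\eta,\eta'}$ adds $\pm(v_{\eta'}-v_\eta)$ to $\epsilon$. The space $V_\mu=V_{\mu-\pi}$ is the knot Floer homology of the core, and on it the grading $\frac12\epsilon\cdot F$ has width $p-\chi(F)<2p$ \cite[Theorem 2.2]{NW}.

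Take the least $b$ for which \eqref{killed} holds; it is positive because $x_{\theta_n}\ne0$. By \eqref{exact},
$$
(\psi^+)^{b-1}x_{\theta_n}=\psi^-_{\mu-\pi,\theta_{n+b-1}}z
$$
for a nonzero homogeneous element $z\in V_{\mu-\pi}$. Comparing Euler classes, we find
$$
\epsilon(z)=\epsilon(x_{\theta_n})+v_{\theta_n}+(2b-1)v_\mu,\qquad \epsilon(x_\mu)=\epsilon(x_{\theta_n})+v_{\theta_n}-v_\mu.
$$
The gradings of the nonzero elements $z$ and $x_\mu$ thus differ by $bp$. This forces $b=1$, and so $x_\mu=\psi^-_{\mu-\pi,\mu}z$. The same argument for $-M$ gives $y_\mu=y'\circ\psi^-_{\mu,\mu+\pi}$ for some $y'$.

It follows that $\psi^-_{\mu-\pi,\mu+\pi}z\neq0$. By the first part of Lemma \ref{torsion}, both elements $\psi^\pm_{\mu-\pi,\mu}z\in V_\mu$ are nonzero. Their Euler classes are $\epsilon(z)\pm2v_\mu$, so their gradings differ by $2p$. This exceeds the width of $V_\mu$.
\end{proof}

\begin{corollary}\label{cor} {\rm (a)} A compact, orientable, irreducible 3-manifold with torus boundary has at most one slope whose filling is irreducible and carries no tight contact structure with either orientation.

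{\rm (b)} For every link in an integer homology sphere there is a constant $R$ with the following property. If a surgery on the link is irreducible and all its coefficients satisfy $|p_i/q_i|\ge R$, then it carries a tight contact structure with one of its orientations.
\end{corollary}

\begin{proof} Irreducible manifolds with $b_1>0$ carry tight structures \cite{Ga, ET, KR}, and Theorem \ref{main} covers the remaining fillings. This proves (a).

For (b), let $E$ be the link exterior and $\ell_{ij}$ the linking numbers. Describe a class $u\in H_2(E,\d E;\Q)$ by its intersection numbers $u_i$ with the meridians. It meets the $i$th surgery slope in $p_iu_i+q_i\sum_{j\neq i}\ell_{ij}u_j$ points. For large $R$ this system of linear forms is diagonally dominant. So the surgered manifold $Y$ is a rational homology sphere, and the class $u$ that meets the first slope once and the other slopes zero times satisfies $0<\max|u_i|\le2/R$. Thus, for large $R$, the class $u$ is not integral and has Thurston norm less than $1$.

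The first property means that the first surgery core is not null-homologous in $Y$. It does not lie in a ball, so its exterior is irreducible. Capping off a norm-minimizing surface for a multiple of $u$ in the other surgery tori shows that this core has rational genus less than $1/2$. Now apply Theorem \ref{genus}.
\end{proof}

\begin{remark} Suppose that a hyperbolic manifold $Y$ has no tight contact structure with either orientation. By Corollary \ref{cor}, it is isolated: every irreducible manifold obtained by nontrivial surgery on a knot in $Y$ that does not lie in a ball has one. By Theorem \ref{genus}, all these knots have rational genus at least $1/2$. Our argument cannot rule out such a $Y$, because it does not distinguish $Y$ from the manifold of the next section.
\end{remark}

\section{An Example}

We now apply Theorem \ref{main} in a case where the number $s$ can be located exactly. For a knot in an integer homology sphere, label slopes by the usual surgery coefficient $r$. Stabilizing a Legendrian knot lowers its contact framing, so the angle increases from $0$ to $\pi$ as $1/r$ increases from $-\infty$ to $\infty$.

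Let $K$ be any knot in $Y=P\#-P$ whose exterior $M$ is irreducible. By \cite{My} we can take $M$ to be hyperbolic. Every contact structure on $Y$ or $-Y$ is overtwisted \cite{EH}, so there is no tight structure from which to start a contact surgery. For us this is the information that is needed. Taking $\nu$ to be the meridian in Theorem \ref{main}, we see that $Y_r(K)$ carries a positive tight contact structure for every rational $r<0$. Taking $\mu$ to be the meridian, we see that it carries a negative one for every rational $r>0$. Thus $s$ is the angle of the meridian, and exactly one rational homology sphere filling of $M$ has no tight structure. The exception in Theorem \ref{main} cannot be removed, even for hyperbolic $M$.

Finally, let $K'$ be a Whitehead double of $K$. Its exterior is the union of $M$ and the Whitehead link exterior along an incompressible torus, so it is irreducible. The knot $K'$ has Seifert genus one, and hence rational genus $1/2$. Since neither $Y$ nor $-Y$ has a tight contact structure, the strict inequality in Theorem \ref{genus} cannot be relaxed.

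\end{document}
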